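\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\BR}{{\bf R}}
\newcommand{\BS}{{\bf S}}
\newcommand{\BG}{{\bf G}}
\newcommand{\BH}{{\bf H}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bs}{{\bf s}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\liek}{{\mathfrak k}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
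\newcommand{\Sch}{{\mathsf P}}
\newcommand{\bA}{{\mathbb A}}

\title[Hyperbolic and horocyclic conformal flows]{Hyperbolic and horocyclic conformal flows on smooth closed Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the identity component of the conformal group of a smooth, closed Lorentzian four-manifold preserves a metric in the conformal class as soon as the Weyl tensor has a nonzero scalar invariant at a single point. An analogous theorem holds in every higher dimension. Analyticity is not assumed, and the metric may be conformally flat on open sets. The key result is that hyperbolicity of a conformal flow spreads from a compact invariant set with nonempty interior to the whole manifold. We also construct, in every dimension, essential conformal flows that preserve a continuous metric in the conformal class. In dimension three these flows are minimal and uniquely ergodic.
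\end{abstract}

\maketitle

\section{Introduction}

A group of conformal transformations of a semi-Riemannian manifold $(M,g)$ is \emph{essential} if it preserves no smooth metric in the conformal class. A conformal vector field is essential if its flow is. By the theorem of Ferrand and Obata \cite{ferrand,obata}, the round sphere is the only closed Riemannian manifold with essential conformal group. This article concerns the Lorentzian counterpart of that theorem. Manifolds are connected, and metrics are $C^\infty$ unless another regularity is specified.

\subsection{The Lorentzian Lichnerowicz conjecture}

Closed Lorentzian manifolds with essential conformal group occur in infinitely many topological types \cite{frances.essentiel}, so a rigidity statement can only describe their local geometry. The following conjecture originates in \cite{dag}. Its analogue in higher signature is false \cite{frances.pq}.

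\begin{conjecture}\label{conj.llc}
A closed Lorentzian manifold of dimension $\geq 3$ with essential conformal group is conformally flat.
\end{conjecture}

Dumitrescu, Frances, Melnick, Pecastaing and Zeghib single out the case of one-parameter groups \cite[Conj.~2]{dfmpz}.

\begin{conjecture}\label{conj.vf}
A closed Lorentzian manifold of dimension $\geq 3$ with an essential conformal vector field is conformally flat.
\end{conjecture}

They prove a local form of it for real-analytic metrics: unless the metric is conformally flat, every point has a neighborhood on which the field is Killing for some metric in the class. Conjecture \ref{conj.llc} has been established for real-analytic metrics when $M$ is simply connected \cite{mp}, and for the identity component of the conformal group when $\dim M=3$ \cite{fm.3d}. Results for smooth metrics have relied on the structure of the acting group \cite{pecastaing.sl2,pecastaing.solvable} or on local homogeneity \cite{mehidi}; see also \cite{lmz}.

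The difficulty with smooth metrics is easy to describe. A scalar invariant of the Weyl tensor gives an invariant metric on the open set where it is nonzero. This metric degenerates at the boundary of that set, and beyond the boundary the conformal structure may be flat, with no local invariants at all. A nonflat region and a flat region with essential dynamics could conceivably coexist in one manifold.

\subsection{Statement of the main theorems}

Let $W$ be an algebraic Weyl tensor on $\BR^{1,n-1}$. The closure of its $\OO(1,n-1)$-orbit contains a unique closed orbit, which we call the \emph{semisimple part} of $W$. The semisimple part is zero exactly when all polynomial scalar invariants of $W$ vanish (see Section \ref{sec.git}).

\begin{theorem}\label{thm.main}
Let $(M,g)$ be a closed Lorentzian manifold of dimension $n\geq 4$. Suppose that, at some point, the semisimple part of the Weyl tensor is not fixed by any conjugate of $\SO^0(1,2)$. Then $\Conf(M,g)^0$ is inessential. If moreover $\Conf(M,g)^0$ is noncompact, then the full group $\Conf(M,g)$ is inessential.
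\end{theorem}

For $n=4$, the space of Weyl tensors is a sum of two five-dimensional irreducible $\SO^0(1,2)$-modules, so it contains no nonzero fixed vector. The Weyl tensors with vanishing invariants are those of Petrov type III, N or O. Theorem \ref{thm.main} therefore reduces Conjecture \ref{conj.vf} in dimension four to these types.

\begin{corollary}\label{cor.4d}
If a closed Lorentzian four-manifold admits an essential conformal vector field, or more generally if $\Conf(M,g)^0$ is essential, then its Weyl tensor is of Petrov type {\rm III}, {\rm N} or {\rm O} at every point.
\end{corollary}

Theorem \ref{thm.main} follows from a dynamical statement in which curvature does not appear. Call a conformal vector field \emph{bounded} if its flow is relatively compact in $\Conf(M,g)$. Bounded fields are inessential, by averaging.

\begin{theorem}\label{thm.spread}
Let $(M,g)$ be a closed Lorentzian manifold of dimension $\geq3$, and $Y$ an unbounded conformal vector field. Suppose there is a nonempty invariant open set $U$ such that $Y$ is spacelike on $\overline U$ and the flow preserves a continuous field of Lorentzian $2$-planes on $\overline U$. Then $Y$ is spacelike on all of $M$, and hence Killing for $g/g(Y,Y)$. Moreover, there is a continuous invariant splitting
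$$TM=E^+\oplus E^0\oplus E^-,$$
where $E^+$ and $E^-$ are lightlike lines, uniformly expanded and contracted, respectively, and $E^0=(E^+\oplus E^-)^\perp$.
\end{theorem}

We do not prove Conjecture \ref{conj.vf} in full. The case left open by Theorem \ref{thm.main} is that of Weyl tensors whose semisimple part has a unipotent symmetry at every point. Our last theorem exhibits a new kind of essential flow with unipotent dynamics.

\begin{theorem}\label{thm.examples}
Let $\Gamma<\SL_2(\BR)$ be a torsion-free cocompact lattice, and $n\geq3$. There is a real-analytic, conformally flat Lorentzian manifold $M$, homeomorphic to $\Gamma\backslash\SL_2(\BR)$ if $n=3$ and to $\Gamma\backslash\SL_2(\BR)\times\BS^{n-3}$ if $n\geq4$, with a nowhere-vanishing lightlike conformal vector field whose flow
\begin{enumerate}
\item preserves a continuous metric in the conformal class;
\item preserves no Lipschitz metric in the conformal class, and in particular is essential;
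\item is topologically conjugate to a continuous time change of the horocycle flow, acting trivially on the second factor.
\end{enumerate}
For $n=3$ the flow is minimal and uniquely ergodic.
\end{theorem}

Essentiality of a flow therefore need not come from unbounded conformal distortion. It can coexist with an invariant volume of continuous positive density, and with the absence of zeros and closed orbits. In Riemannian signature, by contrast, a flow preserving a continuous metric is bounded. The examples also show that the Lorentzian plane in Theorem \ref{thm.spread} cannot be replaced by a single lightlike line (Remark \ref{rem.sharp}).

\subsection{Earlier work and outline}

Section \ref{sec.reduction} derives the hypotheses of Theorem \ref{thm.spread} from the curvature condition. It uses Poincar\'e recurrence to produce infinitesimal isotropy, an idea of Gromov that Frances applied to Lorentzian isometries in \cite{frances.3d}. Sections \ref{sec.hyperbolic}--\ref{sec.global} prove Theorem \ref{thm.spread}. The stable lightlike hypersurfaces appearing there are a uniformly hyperbolic case of those of Zeghib \cite{zeghib}. The main task is to enlarge a hyperbolic set while preventing both the collision of its two lightlike directions and the degeneration of the metric $g/g(Y,Y)$. The last obstruction turns out to be a singularity of balanced type, in the terminology of \cite{dfmpz}. Theorem \ref{thm.examples} is proved in Section \ref{sec.examples}, which is independent of the others. The nonsmooth invariant graph used there is of the kind that appears in Barbot's deformations of flag structures on Seifert manifolds \cite{barbot}.

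\section{Reduction to an invariant field of Lorentzian planes}
\label{sec.reduction}

Throughout, $\{\varphi^t\}$ is the flow of a conformal vector field $Y$ on the closed manifold $M$, and $|\cdot|$ is an auxiliary Riemannian norm.

\begin{lemma}\label{lem.proper}
Let $Y$ be unbounded, and Killing for a smooth metric in the conformal class on an invariant open set $O$. If $|t_k|\to\infty$ and the points $x_k$ and $\varphi^{t_k}x_k$ remain in a compact subset of $O$, then $\|D_{x_k}\varphi^{t_k}\|\to\infty$.
\end{lemma}

\begin{proof}
The $2$-jet of an isometry is determined by its $1$-jet. If the derivatives were bounded along a subsequence, then the $2$-jets of these maps and of their inverses would be bounded. The group $\Conf(M,g)$ acts properly on the Cartan bundle, which is a bundle of $2$-frames \cite[Thms I.3.2, IV.6.1]{kobayashi}, so the subsequence would be relatively compact. But a one-parameter subgroup of a Lie group is either relatively compact or a proper embedding of $\BR$.
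\end{proof}

\subsection{An invariant of Weyl tensors}\label{sec.git}

Let $\mathcal W$ be the $\OO(1,n-1)$-module of algebraic Weyl tensors. Equip it with the Euclidean norm induced by the standard positive-definite product on $\BR^n$, which is invariant under $K=\OO(1)\times\OO(n-1)$. We use the following facts of real invariant theory, from \cite{rs}.
\begin{enumerate}[(i)]
\item The closure of the orbit of $W\in\mathcal W$ contains exactly one closed orbit. The vectors of minimal norm in this closed orbit form a single $K$-orbit $K\cdot W^s$, which depends continuously on $W$.
\item The stabilizer of $W^s$ in $\so(1,n-1)$ is invariant under the Cartan involution.
\item $W^s=0$ if and only if all homogeneous invariant polynomials of positive degree vanish at $W$.
\end{enumerate}
Define
$$\delta(W)=\min\{\|X\cdot W^s\| \ :\ X\in\so(1,n-1) \text{ nilpotent},\ \|X\|=1\}.$$
This function is continuous, invariant, and positively homogeneous of degree one. A nonzero nilpotent element and its image under the Cartan involution generate a conjugate of $\so(1,2)$. By (ii), the hypothesis of Theorem \ref{thm.main} thus says that $\delta(W_x)>0$ for some $x$. The tensors annihilated by some nonzero nilpotent element form a closed invariant set, so
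\begin{equation}\label{eq.nonil}
\delta(W)>0\quad\Longrightarrow\quad W \text{ is annihilated by no nonzero nilpotent element.}
\end{equation}

By (iii), a suitable sum of even powers of invariants is a homogeneous invariant polynomial $J\geq0$, of some degree $d$, vanishing exactly where $W^s=0$. Evaluate $\delta$ and $J$ on the Weyl tensor of $g$ in orthonormal frames, and set
$$U_0=\{\delta(W)>0\},\qquad g_0=J(W)^{1/d}g .$$
The open set $U_0$ is invariant under $\Conf(M,g)$. On $U_0$, the metric $g_0$ is smooth, invariant and of finite volume. The continuous tensor $\delta(W)g$ is invariant on $M$.

\subsection{Recurrence produces a Lorentzian plane}

A \emph{boost} is a nonzero $\BR$-diagonalizable element of $\so(1,n-1)$. Its image is a Lorentzian plane, and its kernel is the orthogonal complement of that plane.

\begin{proposition}\label{prop.reduction}
Suppose that $U_0\neq\emptyset$ and that $Y$ is unbounded. At each $x\in U_0$, the tensor $W_x$ is annihilated by a boost, which is unique up to scale. The images of these boosts form a continuous invariant plane field $F$ on $U_0$, and $Y$ satisfies the hypotheses of Theorem \ref{thm.spread}.
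\end{proposition}

\begin{proof}
For almost every $x\in U_0$ there are $t_k\to\infty$ with $\varphi^{t_k}x\to x$. Read $D_x\varphi^{t_k}$ in a local $g_0$-orthonormal frame. This gives a sequence $A_k\in\OO(1,n-1)$, unbounded by Lemma \ref{lem.proper}, such that $A_k\cdot(W_x,Y_x)\to(W_x,Y_x)$. Orbits of algebraic actions are locally closed, so $A_k=\epsilon_kh_k$, with $\epsilon_k\to1$ and $h_k$ in the stabilizer of $(W_x,Y_x)$. This stabilizer is a noncompact algebraic group. Its Lie algebra therefore contains a boost or a nonzero nilpotent element. Boosts and nilpotent elements together form a closed cone, so the same is true at every $x\in U_0$. By \eqref{eq.nonil}, the element in question is a boost $X$.

Let $X'$ be another boost annihilating $W_x$. Its components in the eigenspaces of $\ad X$ also annihilate $W_x$. Those of nonzero weight are nilpotent, and so they vanish. Hence $X'$ commutes with $X$ and is a multiple of it. The line $\BR X$ has closed graph over $U_0$, by uniqueness and \eqref{eq.nonil}, and thus depends continuously on $x$.

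As $X\cdot Y_x=0$, the field $Y$ is orthogonal to $F$, so it is spacelike or zero at each point of $U_0$. It does not vanish on any open set. The continuous invariant function $I=\delta(W)g(Y,Y)$ is therefore somewhere positive. Take $U=\{I>\epsilon\}$, for small $\epsilon>0$.
\end{proof}

\section{Hyperbolic sets of a conformal flow}
\label{sec.hyperbolic}

Set
$$M^*=\{g(Y,Y)>0\},\qquad \sigma=\sqrt{g(Y,Y)},\qquad \bar g=\sigma^{-2}g .$$
The field $Y$ is Killing for $\bar g$ on $M^*$. In Sections \ref{sec.hyperbolic}--\ref{sec.global}, the exponential map and parallel transport are those of $\bar g$, unless stated otherwise. The letter $C$ denotes constants depending only on $g$, $Y$ and $|\cdot|$. It is important that they do not depend on the invariant sets considered below.

\subsection{Splittings and their expansion rate}

A \emph{splitting} at $x\in M$ is an ordered pair $\bs=(E^+,E^-)$ of distinct lightlike lines in $T_xM$. Vectors in $E^0=(E^+\oplus E^-)^\perp$ are called \emph{central}. For nonzero $e^\pm\in E^\pm$, put
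$$\Theta(\bs)=\frac{|e^+|\,|e^-|}{|g(e^+,e^-)|},\qquad B(e^+,e^-)=\frac12\log\frac{|e^+|}{|e^-|}.$$
A set of splittings over $M^*$ is relatively compact, among splittings over $M^*$, if and only if $\Theta$ and $1/\sigma$ are bounded on it.

For unit lightlike vectors $e^\pm$ in the same half-cone, $|g(e^+,e^-)|$ is comparable to $|e^+-e^-|^2$. Also, for a lightlike vector $e$, the quotient norm on $e^\perp/\BR e$ is comparable to the norm defined by $g$. It follows that
\begin{equation}\label{eq.angle}
\operatorname{dist}(E^+,E^-)\leq C\Theta^{-1/2},\qquad |v|\leq C\Theta^{1/2}\sqrt{g(v,v)}\quad\forall v\in E^0 .
\end{equation}
To see the second inequality, write $v=v_0+ye^+$ with $|v_0|\leq C\sqrt{g(v,v)}$. Then $g(v,e^-)=0$ gives $|y|=\Theta\,|g(v_0,e^--e^+)|\leq C\Theta^{1/2}|v_0|$.

The flow acts on splittings, and
$$b(t,\bs)=B(D\varphi^te^+,D\varphi^te^-)-B(e^+,e^-)$$
is an additive cocycle. Its derivative at $t=0$ is $\beta(\bs)=\frac12(q(E^+)-q(E^-))$, where $q([v])=\frac{d}{dt}\big|_0\log|D\varphi^tv|$ is a smooth function on the compact manifold ${\bf P}(TM)$. By \eqref{eq.angle},
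\begin{equation}\label{eq.rate}
|\beta|\leq C\Theta^{-1/2}.
\end{equation}
Thus the flow can be hyperbolic at a definite rate only where the two lines are well separated.

\subsection{Stable and unstable lines}

A \emph{hyperbolic set of rate $\lambda>0$} is a nonempty compact invariant set $\Lambda$ of splittings over $M^*$ such that, for some constant $D$,
\begin{equation}\label{eq.hyp}
b(t,\bs)\geq\lambda t-D\qquad\forall\,\bs\in\Lambda,\ t\geq0 .
\end{equation}
On $\Lambda$, the flow expands $E^+$ and contracts $E^-$ exponentially, and it is isometric on $E^0$ for $\bar g$. The line $E^\mp$ consists of the vectors tending to $0$ as $t\to\pm\infty$, so the splitting is determined by its base point. We identify $\Lambda$ with a compact subset of $M^*$ carrying a continuous splitting.

Every continuous invariant tensor on $\Lambda$ is annihilated by the boosts of $E^+\oplus E^-$, since a component of nonzero weight would be unbounded along an orbit. In particular, if $\bar\Sch$ is the Schouten tensor of $\bar g$, then for $e\in E^\pm$,
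\begin{equation}\label{eq.tensors}
g(Y,e)=0,\qquad \bar\nabla_eY\in E^\pm,\qquad \bar\Sch(e,e)=\bar\Sch(Y,e)=0 .
\end{equation}

Two points or vectors are \emph{asymptotic} if the distance between their images under the flow tends to $0$ as $t\to+\infty$. For $x\in\Lambda$, define the \emph{lines} $\cL^\pm(x)=\exp_x(E^\pm)$. The next lemma has an evident counterpart for $\cL^+$, with time reversed.

\begin{lemma}\label{lem.lines}
The geodesic $\cL^-(x)$ is complete, and is the set of points asymptotic to $x$. There is $\epsilon>0$ such that, if $x'$ is asymptotic to $x$ and its forward orbit stays $\epsilon$-close to that of $x$, then $\exp_x^{-1}(x')\in E^-$, for the local inverse of $\exp_x$.
\end{lemma}

\begin{proof}
The exponential map commutes with the flow and is a diffeomorphism on balls of uniform size over $\Lambda$. Any vector in $E^-$ is eventually carried into such a ball and tends to $0$. Thus $\cL^-(x)$ is complete and consists of points asymptotic to $x$.

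For $x'$ as in the second statement, write $\varphi^tx'=\exp(w_t)$ with $w_t$ small. By continuity in $t$ and local injectivity of $\exp$, we have $w_t=D\varphi^tw_0$. As $w_t\to0$, it follows that $w_0\in E^-$. Any point asymptotic to $x$ satisfies this hypothesis after applying the flow for a long enough time.
\end{proof}

A hyperbolic set is \emph{saturated} if it contains the lines $\cL^\pm(x)$ of each of its points. These lines are then everywhere tangent to $E^\pm$. Continuous invariant functions on the set are constant along them.

\begin{lemma}\label{lem.seed}
Under the hypotheses of Theorem \ref{thm.spread}, $\overline U$ is a saturated hyperbolic set.
\end{lemma}

\begin{proof}
The orderings of the two lightlike lines of the invariant plane field form a compact invariant set of splittings, which doubly covers $\overline U$. By Lemma \ref{lem.proper}, there is $T$ with $|b(t,\cdot)|\geq1$ on this set for all $t\geq T$. The sign of $b(t,\bs)$ is independent of $t\geq T$ and locally constant in $\bs$, hence constant along orbits. It changes when the two lines are exchanged. The splittings with positive sign satisfy $b(kT,\cdot)\geq k$, so they make $\overline U$ a hyperbolic set.

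The $\bar g$-volume of $U$ is finite, so points recurrent in both time directions are dense in $U$. Let $x$ be one of them, and $x'\in\cL^\pm(x)$. For suitable $t_k\to\mp\infty$, both $\varphi^{t_k}x$ and $\varphi^{t_k}x'$ tend to $x$, so $x'\in U$. Continuity of $\exp$ and of $E^\pm$ then shows that $\overline U$ is saturated.
\end{proof}

\subsection{Uniform estimates for the length of $Y$}

\begin{lemma}\label{lem.harnack}
At every point of a saturated hyperbolic set,
\begin{enumerate}
\item $|d\sigma(e)|\leq C\sigma|e|$ for all $e\in E^\pm$;
\item $|d\sigma(u)|\leq C|u|$ for all $u\in E^0\oplus E^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The line $\cL^\pm(x)$ is a complete lightlike $\bar g$-geodesic along which $\sigma$ is bounded above and below. It is therefore also a complete $g$-geodesic $\gamma$, which we parametrize with $\gamma(0)=x$ and $|\dot\gamma(0)|=1$. The Schouten tensors of $\bar g$ and $g$ satisfy $\bar\Sch\equiv\Sch+\sigma^{-1}\nabla d\sigma$ modulo multiples of $g$. By \eqref{eq.tensors},
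$$(\sigma\circ\gamma)''+\Sch(\dot\gamma,\dot\gamma)\,\sigma\circ\gamma=0 .$$
By compactness of $M$, the coefficient $\Sch(\dot\gamma,\dot\gamma)$ is bounded by $C$ on an interval $[-1/C,1/C]$. A solution which is positive on this interval has uniformly bounded logarithmic derivative at $0$.

(2) Let $e\in E^-$ be a unit vector and $\eta=d\log\sigma$. The two Levi-Civita connections are related by
$$\nabla_eY=\bar\nabla_eY+\eta(e)Y+\eta(Y)e,$$
so $\nabla_eY\equiv\eta(e)Y$ modulo $\BR e$. Write $Y=Y_0+ye$, with $|Y_0|\leq C\sigma$ and $|y|\leq C$. Since $g(u,e)=0$, the conformal Killing equation gives
$$g(\nabla_uY,e)=-g(\nabla_eY,u)=-\eta(e)\,g(Y_0,u).$$
Therefore
$$\sigma\,d\sigma(u)=g(\nabla_uY,Y)=g(\nabla_uY,Y_0)-y\,\eta(e)\,g(Y_0,u).$$
By (1), both terms on the right are bounded by $C\sigma|u|$.
\end{proof}

\section{Saturated hyperbolic sets extend along central geodesics}
\label{sec.extension}

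Let $\Lambda$ be a saturated hyperbolic set of rate $\lambda$. Denote by $\mathcal V_R$ the compact set of central vectors over $\Lambda$ of $\bar g$-length at most $R$. Call $R$ \emph{admissible} if $\exp$ is defined on $\mathcal V_R$. The admissible radii form an interval $[0,R_0)$, with $0<R_0\leq\infty$. For admissible $R$, let $\Lambda_R$ be the set of splittings obtained from those of $\Lambda$ by parallel transport along the geodesics $s\mapsto\exp(sv)$, $0\leq s\leq1$, with $v\in\mathcal V_R$. The velocities of these geodesics are central for the transported splittings. The aim of this section is the following.

\begin{proposition}\label{prop.extension}
Every $R\geq0$ is admissible, and $\Lambda_R$ is a saturated hyperbolic set of the same rate $\lambda$.
\end{proposition}

\subsection{Transport preserves saturation}

\begin{lemma}\label{lem.saturation}
For admissible $R$, the set $\Lambda_R$ is a saturated hyperbolic set of rate $\lambda$. Moreover, for $v\in\mathcal V_R$ and $w\in E^-$ at the same point, $\exp(v+w)$ is defined and belongs to $\cL^-(\exp v)$.
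\end{lemma}

\begin{proof}
Parallel transport commutes with the flow and, by compactness, changes $B$ by a bounded amount. Thus $\Lambda_R$ is compact, invariant, and satisfies \eqref{eq.hyp} with a larger $D$. The vectors $v+w$ and $v$ are asymptotic, and $\exp$ is defined and uniformly continuous on a neighborhood of $\mathcal V_R$. The second assertion follows from Lemma \ref{lem.lines}.

We prove saturation for stable lines; the unstable case is symmetric. Let $v\in\mathcal V_R$ have base point $x$, and put $z=\exp v$. For $e\in E^-_x$, transport $v$ along $\cL^-(x)$ to $\exp_xe$. The result is orthogonal to $E^-$. Its projection to $E^0$ along $E^-$ is a vector $v(e)\in\mathcal V_R$. This construction is continuous, commutes with the flow, and gives $v(0)=v$. Hence $v(e)$ is asymptotic to $v$, and its forward orbit stays uniformly close to that of $v$ when $e$ is small. By Lemma \ref{lem.lines}, there is $\epsilon>0$, independent of $v$, such that for $|e|\leq\epsilon$,
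$$\exp(v(e))=\exp_z(f_v(e)),\qquad f_v(e)\in E^-_z .$$
Here $f_v(e)$ is continuous in $(v,e)$, and $f_v(0)=0$.

We claim that $f_v$ is injective, if $\epsilon$ is small enough. Suppose that $f_v(e)=f_v(e')$. The final velocities of the geodesics defined by $v(e)$ and $v(e')$ are central vectors at the same point of $\Lambda_R$. They are asymptotic, and the flow is isometric on $E^0$, so they are equal. The two geodesics then coincide, whence $\exp_xe=\exp_xe'$ and $e=e'$.

The image of $f_v$ is thus an interval containing $0$ in its interior. By compactness of $\mathcal V_R$, it contains an interval of uniform size centered at $0$. So $\Lambda_R$ contains a stable segment of uniform size around each of its points. Since $\Lambda_R$ is invariant and the flow contracts stable lines, it contains them entirely.
\end{proof}

\subsection{The length of $Y$ stays bounded below}

\begin{lemma}\label{lem.sigma}
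The function $\mu(R)=\min_{\Lambda_R}\sigma$ satisfies $\mu(R)\geq e^{-CR}\mu(0)$ for all $R<R_0$.
\end{lemma}

\begin{proof}
The function $\mu$ is continuous and nonincreasing. It suffices to show that, for $0<R<R_0$,
\begin{equation}\label{eq.dini}
\log\mu(R-\epsilon)\leq\log\mu(R)+C\epsilon+o(\epsilon)\qquad\text{as }\epsilon\to0^+ .
\end{equation}
Let $z=\exp v$, with $v\in\mathcal V_R$, realize $\mu(R)$. If $v$ has length less than $R$, then \eqref{eq.dini} is clear. Otherwise, let $v'$ be the $\bar g$-unit central vector at $z$ pointing back along the geodesic, so that $\exp_z(\epsilon v')\in\Lambda_{R-\epsilon}$.

The norm $|v'|$ may be large, but it can be reduced by adding a stable vector. Indeed, $g(v',v')=\sigma(z)^2$, so there is $u\in v'+E^-$ with $|u|\leq C\sigma(z)$. Apply Lemma \ref{lem.saturation} to the saturated hyperbolic set $\Lambda_R$. For small $\epsilon$, the point $\exp_z(\epsilon u)$ lies on the stable line of $\exp_z(\epsilon v')$, and hence in $\Lambda_{R-\epsilon}$. By Lemma \ref{lem.harnack}(2), $|d\log\sigma(u)|\leq C$. This gives \eqref{eq.dini}.
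\end{proof}

\subsection{Proof of Proposition \ref{prop.extension}}

Suppose that $R_0<\infty$. By Lemma \ref{lem.sigma}, all the sets $\Lambda_R$ with $R<R_0$ lie over one compact subset of $M^*$. Let $c$ be a central geodesic issuing from $\Lambda$, of unit $\bar g$-speed, with parallel vector fields $e^\pm\in E^\pm$ along it. Then
$$\frac d{ds}\log|e^\pm|=q'(\dot c,E^\pm),$$
where $q'$ is a smooth function on $TM^*\times_{M^*}{\bf P}(TM^*)$, linear in its first argument. For $s<R_0$, the two estimates in \eqref{eq.angle} compensate each other:
$$\Big|\frac d{ds}B(e^+,e^-)\Big|\leq C_1|\dot c|\operatorname{dist}(E^+,E^-)\leq C_2 ,$$
with $C_1$ and $C_2$ depending on the compact subset of $M^*$, but not on $c$ or $s$.

Apply this bound to $c$ and to $\varphi^t\circ c$. It shows that \eqref{eq.hyp} holds on every $\Lambda_R$, $R<R_0$, with the single constant $D'=D+2C_2R_0$. Choose $T$ with $\lambda T-D'\geq1$. Every orbit segment of length $T$ in $\Lambda_R$ contains a splitting with $\beta\geq1/T$, and there $\Theta\leq CT^2$ by \eqref{eq.rate}. In time $T$, the flow changes $\Theta$ by a bounded factor. Hence $\Theta$ is bounded on the union of the $\Lambda_R$.

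By \eqref{eq.angle}, the velocities $\dot c(s)$, $s<R_0$, remain in a compact subset of $TM^*$. All these geodesics therefore extend beyond time $R_0$, a contradiction. Thus $R_0=\infty$, and Lemma \ref{lem.saturation} completes the proof. \qed

\section{A saturated hyperbolic set implies global hyperbolicity of the flow}
\label{sec.global}

Assume the hypotheses of Theorem \ref{thm.spread}. By Lemma \ref{lem.seed} and Proposition \ref{prop.extension}, the formulas
$$\Lambda^0=\overline U,\qquad \Lambda^{j+1}=(\Lambda^j)_1$$
define an increasing sequence of saturated hyperbolic sets, all of the same rate $\lambda$. For $z\in\Lambda^j$, let $\Sigma(z)$ be the image under $\exp_z$ of the vectors $v+w$, where $w\in E^-$ and $v\in E^0$ has $\bar g$-length less than $1$. Near $z$, it is a smooth hypersurface transverse to $E^+$. By Lemma \ref{lem.saturation},
\begin{equation}\label{eq.hypersurface}
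\Sigma(z)\subset\Lambda^{j+1}.
\end{equation}

We will show that the sequence is eventually constant. Suppose it is not. Each difference $\Lambda^{j+1}\setminus\Lambda^j$ is then nonempty and invariant, so by \eqref{eq.hyp} it contains a point $z_j$ at which $\beta\geq\lambda/2$. By \eqref{eq.rate}, $\Theta(z_j)$ is bounded. Along a subsequence, $z_j$ converges to a point $y\in M$, and the splittings converge to a splitting $(E^+_y,E^-_y)$ with $\beta\geq\lambda/2$.

\subsection{The limit point is a singularity}

Suppose that $y\in M^*$. The local hypersurfaces $\Sigma(z_j)$ and the local unstable lines $\cL^+(z_j)$ converge in the $C^1$ topology to submanifolds meeting transversely at $y$. For large $i$ and $j$ in the subsequence, $\cL^+(z_i)$ therefore meets $\Sigma(z_j)$. By \eqref{eq.hypersurface} and saturation, $z_i\in\Lambda^{j+2}$. This is false for $i\geq j+2$.

Hence $\sigma(z_j)\to0$. The vectors $Y_{z_j}$ are central and $\Theta(z_j)$ is bounded, so $Y_y=0$ by \eqref{eq.angle}.

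\subsection{The singularity is balanced}

We use the standard tractor bundle $\cT$, the bundle with fiber $\BR^{2,n}$ associated to the normal Cartan connection; see \cite{beg}. A metric in the conformal class identifies $\cT$ with $\BR\oplus TM\oplus\BR$. The quadratic form is $2\alpha\rho+g(v,v)$, and the connection is
$$\nabla_u(\alpha,v,\rho)=\big(u.\alpha-g(u,v),\ \nabla_uv+\rho u+\alpha\Sch(u)^\sharp,\ u.\rho-\Sch(u,v)\big).$$
The line $\bx=\BR(0,0,1)$ is canonical, and $TM\cong\operatorname{Hom}(\bx,\bx^\perp/\bx)$. Along a lightlike geodesic $\gamma$, the isotropic plane spanned by $\bx$ and $(0,\dot\gamma,0)$ is parallel, while the line $\bx$ has nonzero derivative in it.

The flow acts on $\cT$. The difference $\bA=\nabla_Y-L_Y$ between the covariant and Lie derivatives is a smooth skew-symmetric endomorphism of $\cT$ over all of $M$. By the Killing transport equation \cite[Sec.~3.1.3]{dfmpz}, $\nabla_u\bA$ is, up to sign, the curvature of $\cT$ evaluated on $(Y,u)$. In particular, $\bA$ is parallel along any curve to which $Y$ is tangent. At the singularity $y$, the endomorphism $\bA_y$ generates the action of the flow on $\cT_y$, and it preserves $\bx$.

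Over a hyperbolic set, define lines $\ell^\pm=(0,E^\pm,0)\subset\bx^\perp$, using the metric $\bar g$. Since $Y$ is Killing for $\bar g$,
$$\bA(0,e,0)=\big(-\bar g(Y,e),\ \bar\nabla_eY,\ -\bar\Sch(Y,e)\big).$$
By \eqref{eq.tensors}, $\ell^\pm$ are eigenlines of $\bA$, with opposite eigenvalues $\pm\kappa$. The function $\kappa$ is continuous and invariant, hence constant along the lines $\cL^\pm$.

With respect to $g$, the line $\ell^\pm$ is spanned by $(0,e,-d\log\sigma(e))$, for $e\in E^\pm$. By Lemma \ref{lem.harnack}(1), after passing to a subsequence, $\ell^\pm(z_j)$ converge to isotropic eigenlines $\ell^\pm_y\subset\bx^\perp$ of $\bA_y$ which project to $E^\pm_y$. They are not orthogonal to each other. Denote their eigenvalues by $\pm\kappa_0$. The lines $E^\pm_y$ are eigenlines of $D_y\varphi^t$, and $\beta\neq0$ for this splitting, so $\kappa_0\neq0$.

\begin{lemma}\label{lem.double}
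The eigenspace of $\bA_y$ for the eigenvalue $-\kappa_0$ has dimension at least two.
\end{lemma}

\begin{proof}
Parametrize the lines $\cL^+(z_j)$ as $g$-geodesics $\gamma_j$ with unit initial velocity. On a fixed interval around $0$, a subsequence converges to a lightlike geodesic $\gamma$ through $y$, tangent to $E^+_y$. The flow fixes $y$ and preserves $E^+_y$. Thus $Y$ is tangent to $\gamma$ near $y$, and $\bA$ is parallel along $\gamma$ there.

Fix a small $s\neq0$. The line $\ell^-(\gamma_j(s))$ is an eigenline of $\bA$ with eigenvalue $-\kappa(z_j)$, and it is orthogonal to $\bx$. Take a limit point of these lines, and transport it along $\gamma$ to $y$. The result is an eigenline $\ell$ of $\bA_y$ with eigenvalue $-\kappa_0$. It is orthogonal to the transport of $\bx_{\gamma(s)}$, which is a line in $\bx_y\oplus\ell^+_y$ different from $\bx_y$. But $\bx_y$ is the only line of this plane orthogonal to $\ell^-_y$. Hence $\ell\neq\ell^-_y$.
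\end{proof}

The subspace $(\ell^+_y\oplus\ell^-_y)^\perp$ has Lorentzian signature, is $\bA_y$-invariant, and contains $\bx_y$. By Lemma \ref{lem.double}, the restriction of $\bA_y$ to it has the nonzero real eigenvalue $-\kappa_0$, so it is loxodromic. It has exactly two isotropic eigenlines, with eigenvalues $\pm\kappa_0$, and it is a rotation on their orthogonal complement. One of these eigenlines is $\bx_y$, and the other is not orthogonal to $\bx_y$.

The isotropy of $Y$ at $y$ is therefore conjugate into the linear conformal group, so $Y$ is linearizable near $y$ \cite[Prop.~4.2]{frances.locdyn}. Up to reversing time, $D_y\varphi^t$ is the identity on one of the lines $E^\pm_y$, multiplication by $e^{-2|\kappa_0|t}$ on the other, and $e^{-|\kappa_0|t}$ times a rotation on $E^0_y$. In one time direction, every orbit starting near $y$ thus converges to a zero of $Y$. This is impossible for the orbit of $z_j$, which lies in the compact set $\Lambda^{j+1}\subset M^*$.

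\subsection{Proof of Theorem \ref{thm.spread}}

We have shown that $\Lambda^{j+1}=\Lambda^j$ for some $j$. Let $z\in\Lambda^j$. By \eqref{eq.hypersurface}, $\Lambda^j$ contains $\Sigma(z')$ for every $z'\in\cL^+(z)$. Choose coordinates near $z$ in which $\cL^+(z)$ is the vertical axis. For $z'$ near $z$, the hypersurfaces $\Sigma(z')$ contain graphs over a fixed horizontal disc, which vary continuously with $z'$. By the intermediate value theorem, these graphs cover a neighborhood of $z$. So $\Lambda^j$ is open and closed, and $\Lambda^j=M$. \qed

\subsection{Proof of Theorem \ref{thm.main}}

Let $G=\Conf(M,g)$, with Lie algebra $\lieg$. If $G^0$ is compact, it is inessential by averaging, so assume it is not. A connected Lie group is the product of a compact subgroup and finitely many one-parameter subgroups. Hence $\lieg$ contains an unbounded field $Y$.

By Proposition \ref{prop.reduction} and Theorem \ref{thm.spread}, every unbounded $Z\in\lieg$ has $M$ as a hyperbolic set. The Weyl tensor is annihilated by the boosts of the corresponding splitting, so on $U_0$ the plane of that splitting is $F$. Let $(E^+,E^-)$ be the splitting of $Y$, and $U_1$ a connected component of $U_0$. The connected group $G^0$ preserves $U_1$ and the ordered pair $(E^+,E^-)$ over it.

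For $Z\in\lieg$, let $b_Z$ and $\beta_Z$ be the cocycle and the rate of its flow, evaluated on $(E^+,E^-)$. The function $\beta_Z$ is bounded and depends linearly on $Z$. Define a linear form $\chi$ on $\lieg$ by
$$\chi(Z)=\int_{U_1}\beta_Z\,d\vol_{g_0}=\frac1t\int_{U_1}b_Z(t,\cdot)\,d\vol_{g_0}.$$
If $Z$ is bounded, then $b_Z$ is bounded and $\chi(Z)=0$. If $Z$ is unbounded, its splitting on $U_1$ is either $(E^+,E^-)$ or $(E^-,E^+)$, and $\chi(Z)\neq0$ by \eqref{eq.hyp}.

The bounded fields therefore form a hyperplane $\liek$, which is an ideal because boundedness is invariant under conjugation. The corresponding connected subgroup is relatively compact, by the decomposition recalled above. The Lie algebra of its closure consists of bounded fields, so this subgroup is compact. The identity component of the automorphism group of a compact Lie group is compact. Hence $\{\Ad\varphi^t\}$ is bounded on $\liek$, and so on $\lieg=\liek\oplus\BR Y$.

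For every $Z\in\lieg$ and $x\in M$, the vectors $D\varphi^tZ_x$, $t\in\BR$, are consequently bounded. Thus $Z$ is everywhere tangent to $E^0$. The $\Ad G$-invariant bilinear form
$$\langle Z,Z'\rangle=\int_{U_0}g_0(Z,Z')\,d\vol_{g_0}$$
is then positive definite. Let $Z_1,\dots,Z_r$ be an orthonormal basis for it. The smooth function $\tau=\sum_i g(Z_i,Z_i)$ does not depend on this basis, and it is positive because $Y$ does not vanish. The metric $g/\tau$ is $G$-invariant. \qed

\section{Essential flows preserving a continuous metric}
\label{sec.examples}

This section proves Theorem \ref{thm.examples}. We start from the horocycle flow on the anti-de Sitter manifold $\Gamma\backslash\SL_2(\BR)$ and deform the holonomy inside the centralizer of that flow in the conformal group.

\subsection{The model}

Let $V=\BR^2$, with basis $(e_1,e_2)$ and area form $\omega$ such that $\omega(e_1,e_2)=1$. Fix a unit vector $e$ in Euclidean space $\BR^{n-2}$. On $V\oplus\BR^{n-2}\oplus V$, the quadratic form
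$$Q(p,x,q)=|x|^2+2\omega(p,q)$$
has signature $(2,n)$. Let $\mathcal C$ be the set of isotropic vectors with $p\neq0$, pulled back to the universal cover of $V\setminus\{0\}$ in the variable $p$. The manifold ${\bf X}=\mathcal C/\BR_{>0}$ is Lorentzian and conformally flat. Metrics in its conformal class have the form $Q/\sigma^2$, with $\sigma$ a positive function on $\mathcal C$, homogeneous of degree one.

The universal cover $\BG$ of $\SL_2(\BR)$ acts on $\mathcal C$, through its linear action on $p$ and $q$. The following transformations, for $t\in\BR$ and $w\in V$, also preserve $Q$:
\begin{align*}
\varphi^t(p,x,q)&=(p,\ x,\ q+tp),\\
T_w(p,x,q)&=\big(p,\ x+\omega(p,w)e,\ q-\langle x,e\rangle w-\tfrac12\omega(p,w)w\big).
\end{align*}
The maps $\varphi^tT_w$ form a Heisenberg group $\BH$ with center $\{\varphi^t\}$. The group $\BG$ commutes with $\varphi^t$, and $gT_wg^{-1}=T_{gw}$. The generator of $\{\varphi^t\}$ is lightlike and nowhere zero on ${\bf X}$. Its orbits in $\mathcal C$ are the fibers of the projection to $(p,x)$.

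Let $a_t=\operatorname{diag}(e^t,e^{-t})$, and let $N=\{n_t\}$ be the unipotent group with $n_te_1=e_1$ and $n_te_2=e_2+te_1$. We view both as one-parameter subgroups of $\BG$. The quotient $\BG/N$ is the universal cover of $V\setminus\{0\}$, via $g\mapsto ge_1$.

\subsection{Deformation of the holonomy}

The lattice $\Gamma$ is the fundamental group of a closed surface of genus $k\geq2$. As $H^0(\Gamma,V)=H^2(\Gamma,V)=0$, the space $H^1(\Gamma,V)$ has dimension $4k-4$. Fix a cocycle $c:\Gamma\to V$ which is not a coboundary.

The obstruction to lifting $\gamma\mapsto(c(\gamma),\gamma)$ from $V\rtimes\SL_2(\BR)$ to the central extension $\BH\rtimes\SL_2(\BR)$ lies in $H^2(\Gamma,\BR)\cong\BR$. This space is spanned by the Euler class of the preimage $\widetilde\Gamma$ of $\Gamma$ in $\BG$, so the obstruction vanishes on $\widetilde\Gamma$. There is thus a homomorphism $\widetilde\Gamma\to\BH\rtimes\BG$ of the form $\gamma\mapsto h_\gamma\gamma$, where $h_\gamma$ projects to $c(\gamma)\in V$. The maps $\delta_s(\varphi^tT_w)=\varphi^{s^2t}T_{sw}$ are endomorphisms of $\BH$ commuting with the action of $\BG$. For $s\in\BR$, define
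$$\rho_s(\gamma)=\delta_s(h_\gamma)\,\gamma .$$
This is an action of $\widetilde\Gamma$ on $\mathcal C$, commuting with $\{\varphi^t\}$.

A bundle with contractible fibers has a smooth section, so there is a smooth map $h:\BG\to\BH$ with
\begin{equation}\label{eq.equiv}
h(\gamma g)=h_\gamma\,\gamma h(g)\gamma^{-1}\qquad\forall\gamma\in\widetilde\Gamma .
\end{equation}
Its projection $u:\BG\to V$ satisfies $u(\gamma g)=\gamma u(g)+c(\gamma)$.

\begin{lemma}\label{lem.graph}
There is a continuous function $\phi$ on $V\setminus\{0\}$, positively homogeneous of degree one, such that
\begin{equation}\label{eq.graph}
\phi(\gamma p)=\phi(p)+\omega(\gamma p,c(\gamma))\qquad\forall\gamma\in\Gamma .
\end{equation}
No such function is locally Lipschitz.
\end{lemma}

\begin{proof}
For a left-invariant vector field $X$ on $\BG$, the function $g\mapsto g^{-1}(X.u)(g)$ is $\widetilde\Gamma$-invariant, hence bounded. Since $ge_1=e^{-t}ga_te_1$, the derivative of $t\mapsto\omega(ge_1,u(ga_t))$ is $O(e^{-t})$, uniformly in $g$. The limit
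$$\phi(g)=\lim_{t\to+\infty}\omega(ge_1,u(ga_t))$$
therefore exists and is continuous. The same bound, together with $n_\tau a_t=a_tn_{e^{-2t}\tau}$, shows that $\phi$ is right-$N$-invariant. It satisfies $\phi(ga_t)=e^t\phi(g)$ and the analogue of \eqref{eq.graph} for $\widetilde\Gamma$. The cocycle vanishes on the kernel of $\widetilde\Gamma\to\Gamma$, so $\phi$ descends to $V\setminus\{0\}$.

Suppose a homogeneous solution of \eqref{eq.graph} is locally Lipschitz, and write $d\phi_p=\omega(\cdot,w(p))$ almost everywhere. By homogeneity, $w$ is essentially bounded. Differentiating \eqref{eq.graph} gives $w(\gamma p)=\gamma w(p)+c(\gamma)$. The essential range $A$ of $w$ is thus a nonempty compact set, invariant under the affine action of $\Gamma$. The set of differences $A-A$ is bounded and invariant under the linear action, so it is $\{0\}$. The affine action then has a fixed point, and $c$ is a coboundary, a contradiction.
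\end{proof}

By \eqref{eq.graph}, the vector $x-s\phi(p)e$ is invariant under $\rho_s(\widetilde\Gamma)$ and under the flow. Define
$$r=|x-s\phi(p)e|,\qquad \Omega_s=\{r>0\}/\BR_{>0}\subset{\bf X}.$$
Identify $\Omega_s$ with $\{r=1\}$. The map $(p,x,q)\mapsto(p,\,x-s\phi(p)e)$ then identifies the space of orbits of the flow in $\Omega_s$ with $\BG/N\times\BS^{n-3}$. The action of $\widetilde\Gamma$ on this space is by left translation on the first factor.

\subsection{The quotient is a closed manifold}

\begin{proposition}\label{prop.quotient}
For small $s$, there is a $\rho_s$-equivariant homeomorphism $D_s:\BG\times\BS^{n-3}\to\Omega_s$ which carries the right $N$-action to a continuous time change of $\{\varphi^t\}$.
\end{proposition}

\begin{proof}
The continuous function $\psi(g)=\phi(ge_1)-\omega(ge_1,u(g))$ is $\widetilde\Gamma$-invariant. It is differentiable along $N$-orbits, with continuous derivative, because $\phi(ge_1)$ is constant along them. The map $\hat h(g)=h(g)T_{\psi(g)ge_2}$ again satisfies \eqref{eq.equiv}, and its projection $\hat u$ to $V$ satisfies $\omega(ge_1,\hat u(g))=\phi(ge_1)$. Set
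$$D_s(g,\xi)=\delta_s(\hat h(g))\,g\cdot(e_1,\ \xi,\ -\tfrac12e_2).$$
This map is continuous and $\rho_s$-equivariant. Its first two components are $p=ge_1$ and $x=\xi+s\phi(p)e$. So $D_s$ takes values in $\{r=1\}$ and induces the identity on the orbit space $\BG/N\times\BS^{n-3}$.

We can therefore write $D_s(gn_t,\xi)=\varphi^{\theta(t)}D_s(g,\xi)$. The derivative $\theta'(0)$ is a continuous function of $(s,g,\xi)$, is $\widetilde\Gamma$-invariant, and equals $-1/2$ for $s=0$. By cocompactness, it lies in $[-1,-1/4]$ for small $s$. Then $D_s$ maps each $N$-orbit bijectively onto an orbit of the flow. It is a continuous bijection, and a homeomorphism by invariance of domain.
\end{proof}

\subsection{Proof of Theorem \ref{thm.examples}}

Fix a small $s\neq0$ and let $M=\rho_s(\widetilde\Gamma)\backslash\Omega_s$. For $n=3$, keep only the component on which $\xi=e$. By Proposition \ref{prop.quotient}, the action is free, proper and cocompact. Hence $M$ is a closed, real-analytic, conformally flat manifold of the stated topological type, and the flow descends to $M$ and satisfies (3). The continuous metric $Q/r^2$ is invariant, which proves (1).

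Suppose the flow preserves a Lipschitz metric in the conformal class. It lifts to $Q/\sigma^2$, where $\sigma$ is locally Lipschitz on $\{r>0\}$ and invariant under both $\rho_s(\widetilde\Gamma)$ and the flow. The ratio $\sigma/r$ descends to a continuous $\widetilde\Gamma$-invariant function on $\BG/N\times\BS^{n-3}$. The horocycle flow on $\Gamma\backslash\SL_2(\BR)$ is minimal \cite{hedlund,furstenberg}, so this function has a constant value $m>0$ on $\BG/N\times\{e\}$. In other words,
$$\sigma(p,ye,q)=m\,(y-s\phi(p))\qquad\text{whenever } y>s\phi(p).$$
Locally in $p$, fix a large $y$ and choose $q$ as a smooth function of $p$ with $Q(p,ye,q)=0$. Then $\phi$ is locally Lipschitz, contradicting Lemma \ref{lem.graph}. This proves (2).

Finally, the horocycle flow is minimal and uniquely ergodic \cite{furstenberg}, and continuous time changes preserve both properties. \qed

\begin{remark}\label{rem.sharp}
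For $n\geq5$, let $Y$ generate the flow above, and let $Z$ be a nonzero infinitesimal rotation of the variable $x$ with $Ze=0$. It commutes with $Y$ and with $\rho_s(\widetilde\Gamma)$. The field $Y+Z$ is spacelike on the closure of the invariant open set $\{|Zx|>\epsilon r\}$ in $M$, and its flow preserves the lightlike line field $\BR Y$. It is nevertheless essential: $Z$ vanishes on the locus $\xi=e$, so the proof of (2) applies unchanged. Theorem \ref{thm.spread} thus fails if the invariant Lorentzian plane is replaced by an invariant lightlike line.
\end{remark}

\end{document}
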